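\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lema}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exe}[thm]{Example}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\K{\mathbb{K}}
\def\O{\mathcal{O}}
\def\calL{\mathcal{L}}
\def\calF{\mathcal{F}}
\def\eps{\varepsilon}
\def\II{\mathrm{II}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Proj}{Proj}

\title{Linear systems of quadrics and the K-stability of their base loci}
\author{Claude}
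\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a linear system spanned by $c$ quadrics in $N>6c$ variables is GIT semistable, polystable or stable exactly when its base locus is a Fano complete intersection that is K-semistable, K-polystable or K-stable, respectively. The GIT quotient is therefore a connected component of the K-moduli space. The statement fails if $6$ is replaced by any constant less than $4$. We prove the same equivalence with weighted hyperplanes as a boundary, which identifies wall crossing for K-stability with variation of GIT.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Fano complete intersection of quadrics gives rise to two moduli problems. Geometric invariant theory (GIT) compactifies the space of linear systems of quadrics, and K-stability compactifies the space of their base loci. The first construction is explicit. The second is intrinsic, but its boundary points need not be intersections of quadrics at all.

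In \cite{HPZ}, Hattori, Papazachariou and Zanardini compare the GIT stability of a net of quadric surfaces with that of its discriminant, and with the singularities of the log pairs formed by its generators. They ask whether GIT moduli of linear systems can be related to other significant moduli spaces, and whether there is a connection with wall crossing for K-moduli \cite[Question 6.2]{HPZ}. We answer both parts for any number of quadrics, provided that the number of variables exceeds a fixed multiple of the number of equations.

\begin{thm}\label{thm:main}
Let $\calL$ be a linear system spanned by $c$ independent quadrics in $\P^{N-1}$, let $X$ be its base scheme, and assume that $N>6c$. The following are equivalent.
\begin{enumerate}[(i)]
\item $\calL$ is GIT semistable (resp.\ polystable, stable) for the action of $\SL(N)$.
\item $X$ has codimension $c$ and is a K-semistable (resp.\ K-polystable, K-stable) Fano variety.
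\end{enumerate}
Moreover, $[\Gr(c,S^2(\C^N)^\vee)^{\mathrm{ss}}/\PGL(N)]$ is a connected component of the K-moduli stack, and the GIT quotient is a connected component of the K-moduli space.
\end{thm}

A linear bound on $N$ is the best one can hope for. There are semistable systems with reducible base locus and with $N/c$ arbitrarily close to $4$ (Example \ref{exe:four}). We do not determine the optimal constant, which lies between $4$ and $6$.

For pencils, the conclusion of Theorem \ref{thm:main} is due to Mabuchi and Mukai \cite{MM} in dimension two and to Spotti and Sun \cite{SS} in all dimensions. For $c\ge3$, earlier results concern smooth members. The general one is K-stable \cite{CDG}, and so is every smooth intersection of three quadrics in $\P^6$ \cite{AZ}. It is conjectured that all smooth members are K-stable \cite[Conjecture 1.2]{CDG}. As they are GIT stable \cite{Ben}, Theorem \ref{thm:main} includes this statement when $\dim X\ge5c$. Its main content, however, is about singular members.

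The usual way to identify K-moduli with GIT is to control the singularities of a limit by Liu's volume inequality \cite{Liu} and a gap theorem for local volumes, as in \cite{SS}; see \cite{ODP} for the gap in all dimensions. Here the resulting bound on the volume density is of order $(2/e)^c$, far below the gap when $c$ is large. Our proof does not study limits. It verifies the valuative criterion directly.

The method also allows a boundary. Fix positive rational numbers $d_1,\ldots,d_s$, with $s\ge0$, and put
\[
\tau=d_1+\cdots+d_s,\qquad \gamma=\frac{N+\tau}{2(N-c)}.
\]

\begin{thm}\label{thm:log}
Let $\calL$ and $X$ be as above, let $H_1,\ldots,H_s$ be hyperplanes, and put $D=\sum d_jH_j$. If $N>6c+5\tau$, the following are equivalent.
\begin{enumerate}[(i)]
\item $(\calL,H_1,\ldots,H_s)$ is GIT semistable for the linearization $\O(\gamma,d_1,\ldots,d_s)$.
\item $X$ has codimension $c$ and $(X,D|_X)$ is a K-semistable log Fano pair.
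\item For all generators $Q_1,\ldots,Q_c$ of $\calL$, the pair $(\P^{N-1},\gamma\sum Q_i+D)$ is a K-semistable log Fano pair.
\end{enumerate}
Conditions (i) and (ii) remain equivalent for polystability and for stability.
\end{thm}

Thus, as the weights vary in this range, the walls for K-stability are exactly those of variation of GIT. For quartic del Pezzo surfaces with a hyperplane section, this comparison was made in \cite{Pap,MGPZ}. Condition (iii) is a K-stability counterpart of the criterion of \cite[Theorem 1.1]{HZ} and of the criteria by log pairs in \cite{HPZ}. The recent preprint \cite{Lin} constructs K-moduli spaces for weighted linear systems and recovers GIT for sufficiently small weights. The coefficient $\gamma$ in (iii) is instead the largest possible one, since beyond it the blowing up of $X$ destabilizes the pair.

As in \cite{HPZ}, there is a criterion on the side of the discriminant $\Delta(\calL)\subset\P^{c-1}$, which parametrizes the singular members of $\calL$.

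\begin{cor}\label{cor:disc}
Let $c\ge2$ and $N>6c$. If $\Delta(\calL)$ is a GIT semistable hypersurface, then $X$ is K-semistable. If it is reduced and GIT stable, then $X$ is K-stable. In particular, for $N\ge19$, a net of quadrics whose discriminant is a reduced curve with only ADE singularities has a K-stable base locus.
\end{cor}

\noindent{\bf Main idea of the proof.}
For a divisorial valuation $w$ over $\C^N$, the K-semistability of projective space is an inequality $A(w)\ge\sigma(w)$ between the log discrepancy and a normalized average order of vanishing. We need a sharp lower bound for the difference when the quadrics of $\calL$ vanish to high order along $w$.

The jets associated with $w$ form a variety $Z$ in a large vector space. We show that $A(w)-\sigma(w)$ is at least half the codimension of the base locus of the second fundamental form of $Z$ (Proposition \ref{prop:gain}). If this codimension is small, projective duality provides a large subvariety of $Z$ that nearly fills a linear space (Lemma \ref{lem:linear}). These two steps do not involve $\calL$. Finally, GIT semistability bounds the dimension of the space of tangent jets of $X$ inside such a linear space (Proposition \ref{prop:count}). The three estimates combine to give exactly the required inequality.

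\subsection*{Organization of the paper}
Section \ref{sec:back} fixes notation and states the results that we quote. Section \ref{sec:jets} derives dimension bounds from GIT semistability. Section \ref{sec:val} treats valuations over affine space. The main results are proved in Section \ref{sec:proof}, and Section \ref{sec:q} lists what remains open.

\section{Background and notations}\label{sec:back}

The ground field is $\C$.

\begin{enumerate}[(N1)]
\item $V=\C^N$ and $W=\C^c$. Generators of $\calL$ are written $Q_i=\{f_i=0\}$, and $f\colon V\times V\to W$ is the symmetric bilinear map with $f(x,x)=(f_1(x),\ldots,f_c(x))$. We write $\widehat X=\operatorname{Spec}R\subset V$ for the cone defined by the $f_i$, and $n=N-c$.
\item $H_j=\{\ell_j=0\}$, and the tuple $(\calL,H_1,\ldots,H_s)$ is abbreviated to $(\calL,D)$. We put
\[
\eps=\frac{2(c+\tau)}{N+\tau},\qquad \rho=\frac{N-2c-\tau}{n}.
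\]
The hypothesis $N>6c+5\tau$ says that $\eps<1/3$. We will use the identities
\begin{equation}\label{eq:const}
\gamma(2-\eps)=1,\qquad N\eps\gamma=2c\gamma+\tau,\qquad \rho=1-\eps\gamma=2\gamma(1-\eps)=2(1-\gamma).
\end{equation}
\item $\O=\C[[t]]$ and $F=\C((t))$. The coefficient of $t^{-1}$ is denoted by $\res$.
\item A valuation on a graded ring is \emph{homogeneous} if it is invariant under scaling. A prime divisor $E$ over a projective variety defines a homogeneous divisorial valuation $\ord_E$ over its affine cone, with the same log discrepancy.
\end{enumerate}

\subsection{The relevant geometric invariant theory}
Choose coordinates $x_1,\ldots,x_N$ and integers $w_1,\ldots,w_N$, and let $w$ be the monomial valuation with these weights. By the Hilbert--Mumford criterion (cf.\ \cite{HZ}), $(\calL,D)$ is semistable if and only if
\begin{equation}\label{eq:HM}
\gamma\sum_{i=1}^c w(f_i)+w(D)\le\eps\gamma\sum_{i=1}^N w_i
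\end{equation}
for every such $w$ and all generators. Here $w(D)=\sum d_jw(\ell_j)$. The left side is largest when the initial forms of the $f_i$ are linearly independent. In that case they span the limit of $\calL$ under the corresponding one-parameter subgroup. If $(\calL,D)$ is semistable and equality holds in \eqref{eq:HM}, then the limit tuple is semistable.

\subsection{K-stability}
Let $v$ be a homogeneous divisorial valuation, or a finitely generated filtration, on a standard graded domain $R$ of dimension $n$. Let $v_m$ be the maximum of $\sum v(g)$ over all bases $\{g\}$ of $R_m$, and set
\[
\sigma(v)=n\lim_{m\to\infty}\frac{v_m}{m\dim R_m}.
\]
Comparing Hilbert series gives the following rule: adjoining a free variable of degree $d$ and weight $u$ increases $\sigma$ by $u/d$. In particular, $\sigma(w)=\sum w_i$ for a monomial valuation.

Suppose that $(\Proj R,B)$ is a log Fano pair with $-(K+B)\sim_\Q\rho n\,\O(1)$. Put
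\[
\beta(E)=A(E)-\ord_E(B)-\rho\,\sigma(\ord_E),
\]
where $A$ is the log discrepancy without boundary. By \eqref{eq:const}, this formula applies with the same $\rho$ to both pairs in Theorem \ref{thm:log}. We use the following results; see also \cite{Xu}.

\begin{enumerate}[(K1)]
\item A log Fano pair is K-semistable if and only if $\beta(E)\ge0$ for all $E$. It suffices to test the \emph{dreamy} divisors, namely those whose filtration is finitely generated. Each nontrivial special test configuration comes from a dreamy divisor $E$, and its Futaki invariant is a positive multiple of $\beta(E)$ \cite{Fuj,Li}.
\item A K-semistable pair has a special degeneration, with Futaki invariant zero, to a unique K-polystable pair \cite{LWX}. Two K-semistable limits of a family over a punctured curve have the same K-polystable degeneration. A pair is K-stable if and only if it is K-polystable with finite automorphism group \cite{BX}.
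\item K-semistability is open in $\Q$-Gorenstein families \cite{BLX}.
\item Let $(Y,B)$ be a K-semistable log Fano pair of dimension $d-1$, and let $L$ be an ample line bundle with $-(K_Y+B)\sim_\Q rL$ and $0<r\le d$. Then the projective cone over $(Y,L)$ is K-semistable for the boundary given by the cone over $B$ plus $(1-r/d)Y_\infty$ \cite{LX,ZZ}.
\end{enumerate}

\subsection{Lattices and arcs}
A \emph{lattice} in $F^d$ is a free $\O$-submodule of rank $d$. A \emph{cylinder} $C\subset F^d$ is the preimage of a constructible subset $C_m$ of $t^{-m'}\O^d/t^m\O^d$. Its codimension is
\[
[C]=md-\dim C_m.
\]
We also write $[C_m]$ for this number. For a lattice it is the order of the determinant of a basis. The dual lattice $U^*=\{\eta\mid\eta(U)\subset\O\}$ satisfies $[U^*]=-[U]$. We need two facts from \cite{ELM} and \cite[Theorem 0.1 and \S\S1--3]{dFEI}.

\begin{enumerate}[({A}1)]
\item Let $C\subset V_\O$ be an irreducible cylinder whose reduction modulo $t$ is not dense in $V$. Then $w(g)=\min_{x\in C}\ord g(x)$ is a divisorial valuation, and $A(w)\le[C]$.
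\item Let $v$ be a divisorial valuation over a normal affine complete intersection of dimension $n$. It is the order along the generic arc of its maximal divisorial set. For $m\gg0$, the image of that set modulo $t^m$ has dimension $nm-A(v)-v(\mathrm{Jac})$, where $\mathrm{Jac}$ is the Jacobian ideal.
\end{enumerate}

\section{Semistable linear systems and their jets}\label{sec:jets}

In this section, $(\calL,D)$ is semistable and $\eps<1/2$. For a lattice $\Lambda\subset V_F$, put $D(\Lambda)=\sum d_jm_j$, where $\ell_j(\Lambda)=t^{m_j}\O$. This number does not decrease on passing to a sublattice.

\begin{lema}\label{lem:lattice}
If $\Lambda\subset V_F$ and $U\subset W_F$ are lattices with $f(\Lambda,\Lambda)\subset U$, then
\[
[U]\le\eps[\Lambda]-D(\Lambda)/\gamma.
\]
\end{lema}

\begin{proof}
Some power $\O(d\gamma,dd_1,\ldots,dd_s)$ has an invariant section that does not vanish at $(\calL,D)$. Regard it as a polynomial in the coefficients of $f$ and of the $\ell_j$. In bases of $\Lambda$ and $U$, the maps $f$ and $t^{-m_j}\ell_j$ have coefficients in $\O$. By invariance and \eqref{eq:const}, the value of the polynomial at these coefficients has order $d(\eps\gamma[\Lambda]-\gamma[U]-D(\Lambda))$. This order is nonnegative.
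\end{proof}

The next lemma is the geometric form of a standard estimate in the circle method (cf.\ \cite{Bir}). It does not use semistability.

\begin{lema}\label{lem:birch}
Let $\eta\mapsto q_\eta$ be a linear map from a vector space $P$ to the quadratic forms on a vector space $T$, both finite-dimensional. Put $P_k=\{\eta\mid\rank q_\eta=k\}$. Then
\[
\codim_T\{x\mid q_\eta(x)=0\text{ for all }\eta\}\ \ge\ \min_k\left(\codim_PP_k+k/2\right).
\]
\end{lema}

\begin{proof}
Specialize to a finite field of odd characteristic, preserving all these dimensions. Over an extension with $q$ elements and a nontrivial additive character $\psi$, the number of common zeros is $q^{-\dim P}\sum_\eta\sum_x\psi(q_\eta(x))$. For $\eta\in P_k$, the inner sum has absolute value $q^{\dim T-k/2}$. Let $q$ grow and apply the Lang--Weil estimates.
\end{proof}

For $\eta\in W_F^\vee$, write $f_\eta=\eta\circ f$ and
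\[
\Lambda_\eta=\{x\in\Lambda\mid f_\eta(x,\Lambda)\subset\O\}.
\]
This lattice is the kernel of the $\C$-bilinear form $\res f_\eta$ on $\Lambda$, so that form has rank $[\Lambda_\eta]-[\Lambda]$. We bound the loci of constant rank through their tangent spaces. Cohen and Moshkovitz used this device to compare slice rank and geometric rank \cite{CM}; see \cite{Der} for the relation of such ranks to stability.

\begin{lema}\label{lem:rank}
Let $U\subset W_F$ be a lattice and $\Theta=\{\eta\in U^*\mid[\Lambda_\eta]-[\Lambda]=k\}$. Then
\[
[\Theta]\ge-\eps([\Lambda]+k)+D(\Lambda)/\gamma.
\]
\end{lema}

\begin{proof}
Work modulo a high power of $t$, and take a smooth point $\eta$ of a component of $\Theta$ of maximal dimension. The derivative of a family of symmetric forms of constant rank vanishes on the kernel. So each tangent vector $\eta'$ satisfies $\res f_{\eta'}(\Lambda_\eta,\Lambda_\eta)=0$. As $\Lambda_\eta$ is an $\O$-module, this gives $f_{\eta'}(\Lambda_\eta,\Lambda_\eta)\subset\O$. The tangent space thus lies in the dual of the lattice $U'$ generated by $U$ and $f(\Lambda_\eta,\Lambda_\eta)$, and $[\Theta]\ge-[U']$. Apply Lemma \ref{lem:lattice} to $\Lambda_\eta$ and $U'$.
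\end{proof}

\begin{prop}\label{prop:count}
For lattices $\Lambda\subset V_F$ and $U\subset W_F$, let
\[
S=\{(x,y)\in\Lambda\times\Lambda\mid f(x,x)\in U,\ f(x,y)\in U\}.
\]
Then
\[
\tfrac12[S]\ge[U]+(1-\eps)[\Lambda]+D(\Lambda)/\gamma.
\]
If equality holds, then it holds in Lemma \ref{lem:lattice} for the lattice generated by $f(\Lambda,\Lambda)$.
\end{prop}

\begin{proof}
The set $S$ is cut out in $\Lambda\times\Lambda$ by the quadratic forms
\[
\res\bigl(f_{\eta_1}(x,x)+2f_{\eta_2}(x,y)\bigr),\qquad(\eta_1,\eta_2)\in U^*\times U^*.
\]
Let $k_2$ be the rank of $\res f_{\eta_2}$ on $\Lambda$, and let $k_1$ be the rank of $\res f_{\eta_1}$ on $\Lambda_{\eta_2}$. The displayed form has rank $k=k_1+2k_2$. Let $\Theta\subset U^*\times U^*$ be the locus with given $k_1$ and $k_2$. Apply Lemma \ref{lem:rank} to $\eta_2$ with the lattice $\Lambda$, and then to $\eta_1$ with the lattice $\Lambda_{\eta_2}$. This gives
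\[
[\Theta]\ge-2\eps[\Lambda]-\eps k+2D(\Lambda)/\gamma.
\]
The codimension of $\Theta$ in $U^*\times U^*$ is $[\Theta]+2[U]$. By Lemma \ref{lem:birch}, applied modulo a high power of $t$, one of these loci satisfies
\[
[S]\ge2[\Lambda]+[\Theta]+2[U]+k/2\ge2[U]+2(1-\eps)[\Lambda]+2D(\Lambda)/\gamma+(\tfrac12-\eps)k.
\]
This proves the inequality. Equality forces $k=0$. Then $\Theta=U'^*\times U'^*$, where $U'$ is generated by $U$ and $f(\Lambda,\Lambda)$, and $U'$ gives equality in Lemma \ref{lem:lattice}. Hence so does its sublattice generated by $f(\Lambda,\Lambda)$.
\end{proof}

\begin{cor}\label{cor:can}
The scheme $X$ is a normal irreducible complete intersection of codimension $c$ with canonical singularities.
\end{cor}

\begin{proof}
Take $\Lambda=V_\O$ and $U=t^mW_\O$, so that $[S]\ge2cm$. Let $J_m=\{x\in V_\O\mid f(x,x)\in U\}$, and let $B\subset\widehat X$ be the locus where $f(x,\cdot)$ has rank less than $c$. Each fibre of $S\to J_m$ has codimension at most $cm$, and at most $cm-1$ if $x(0)\in B$. So $[J_m]\ge cm$, and the part of $J_m$ over $B$ has codimension greater than $cm$.

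For $m=1$, this shows that $\widehat X$ is a complete intersection. For $m=2$, it gives $\codim_VB+c-1>2c$. Thus $\widehat X$ is regular in codimension one, hence normal and irreducible. Every component of $J_m$ has codimension at most $cm$, so none lies over $B$. All jet schemes of $\widehat X$ are therefore irreducible. For a complete intersection, this is equivalent to having canonical singularities \cite[Theorem 0.1]{Mus}.
\end{proof}

For $D=0$, the hypothesis $\eps<1/2$ reads $N>4c$. The following example shows that the constant cannot be lowered.

\begin{exe}\label{exe:four}
Let $V$ be the space of $2a\times a$ matrices $M$, with $a\ge2$, and let $\calL$ be spanned by the entries of $M^{T}M$. Then $N=2a^2$ and $c=a(a+1)/2$, so $N/c=4a/(a+1)$. The group $\mathrm{SO}(2a)\times\SL(a)$ preserves $\calL$ and acts irreducibly on $V$. An unstable point has its stabilizer in a proper parabolic subgroup \cite{Kem}, so $\calL$ is semistable. The matrices of rank $a$ in $\widehat X$ form an open subset. It is disconnected, because $\C^{2a}$ has two families of maximal isotropic subspaces. Hence $X$ is reducible.
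\end{exe}

\section{Valuations and the second fundamental form}\label{sec:val}

This section is independent of $\calL$. Let $Z$ be an irreducible cone in a finite-dimensional vector space. At a general point $z$, let $T_z$ be the tangent space and $\II_z$ the second fundamental form. Define
\[
\nu(Z)=\codim_{T_z}\{y\in T_z\mid\II_z(y,y)=0\}.
\]

\subsection{An interpolation estimate}
Let $\K\supset\C$ be an algebraically closed field with a real valuation $\val$ that is trivial on $\C$. An element is \emph{integral} if its valuation is nonnegative. Let $\calF$ be a finite family of power series over $\K$ whose coefficients have valuation bounded below. We write $\langle\calF\rangle$ for the infimum of the valuations of the maximal minors of its coefficient matrix. It has the following properties.
\begin{enumerate}[(a)]
\item A linear change of the family adds the valuation of its determinant. Moreover, $\langle\calF\sqcup\calF'\rangle\ge\langle\calF\rangle+\langle\calF'\rangle$, with equality if the two families involve disjoint sets of monomials.
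\item A square matrix whose columns are integral combinations of the columns of the coefficient matrix has determinant of valuation at least $\langle\calF\rangle$. In particular, $\langle\calF\rangle$ is invariant under formal changes of variables that are invertible over the valuation ring.
\item Give the variables nonnegative weights. If the lowest-weight parts of the members of $\calF$ are linearly independent, replacing the members by these parts does not decrease $\langle\calF\rangle$.
\end{enumerate}
Properties (a) and (b) follow from the Laplace and Cauchy--Binet formulas. For (c), each nonzero minor of the new family equals the corresponding minor of the old one, which is block triangular.

\begin{lema}\label{lem:interp}
Let $p=(p_1,\ldots,p_N)$ be quadratic forms in $\K[a_1,\ldots,a_N]$ with no common nontrivial zero, and let $J$ be their Jacobian determinant. Suppose that, for some $s\in\K^N$, the equation $p(a)=s$ has $2^N$ distinct solutions $\alpha$, all integral. Let $b_1,\ldots,b_N$ be further variables, and put $z=b+p(a)$. Then
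\[
\bigl\langle a^\lambda z^\mu:|\lambda|+|\mu|\le m\bigr\rangle\le\frac12\max_\alpha\val J(\alpha)\cdot\frac{m^{2N+1}}{(2N+1)!}+O(m^{2N}).
\]
\end{lema}

\begin{proof}
The ring $\K[a]$ is free over $\K[p]$, with a homogeneous basis $h_1,\ldots,h_{2^N}$ in degrees at most $N$. Put $\delta(d)=\langle h_jp^\lambda:\deg h_j+2|\lambda|=d\rangle$.

\emph{Step 1.} For $d>N$, the determinant of the degree $d$ part of the Koszul complex of $p$, taken in monomial bases, is the resultant \cite[Chapter 13]{GKZ}. In the bases $h_jp^\lambda$ it is $\pm1$. Hence $\sum_i(-1)^i\binom Ni\delta(d-2i)$ is constant for large $d$. So there is a real number $\kappa$ with $\delta(d)=\kappa d^N/N!+O(d^{N-1})$, and
\[
\Delta(d):=\sum_{d'\le d}\delta(d')=\kappa\frac{d^{N+1}}{(N+1)!}+O(d^N).
\]
Each basis element of degree $d$ has valuation at least $-Cd$, for a constant $C$. By (a), every subfamily of the basis in degree $d$ then has $\langle\,\cdot\,\rangle=O(d^N)$. Consider the two families
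\[
\calF_l=\{h_jp^\lambda:|\lambda|\le l\},\qquad\calF'_l=\{h_jp^\lambda:\deg h_j+|\lambda|\le l\}.
\]
Both contain the whole basis in degrees at most $2l-N$, and nothing in degrees above $2l+N$. Therefore
\begin{equation}\label{eq:two}
\langle\calF_l\rangle=\Delta(2l)+O(l^N),\qquad\langle\calF'_l\rangle=\Delta(2l)+O(l^N).
\end{equation}

\emph{Step 2.} Take the Taylor coefficients of order at most $l$ of the members of $\calF_l$ at the $2^N$ points $\alpha$. They form a square matrix, to which (b) applies because the points are integral. Replacing $p^\lambda$ by $(p-s)^\lambda$ makes this matrix block triangular. The diagonal block for $|\lambda|=i$ has entries $h_j(\alpha)\operatorname{Sym}^i(dp_\alpha)$. The determinant is therefore
\[
\pm\det\bigl(h_j(\alpha)\bigr)^{\binom{l+N}{N}}\prod_\alpha J(\alpha)^{\binom{l+N}{N+1}}.
\]
It is nonzero, since the $h_j$ form a basis of the reduced ring $\K[a]/(p-s)$. Comparing with \eqref{eq:two} gives $2^{N+1}\kappa\le\sum_\alpha\val J(\alpha)$, and so $\kappa\le\frac12\max_\alpha\val J(\alpha)$.

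\emph{Step 3.} Let $I_m$ be the quantity in the statement. By (a),
\[
I_m+\sum_{|\mu|\le m}\Delta(m-|\mu|)=\bigl\langle h_jp^\lambda z^\mu:\deg h_j+2|\lambda|+|\mu|\le m\bigr\rangle.
\]
On the right we may replace $p^\lambda$ by $(z-p)^\lambda=b^\lambda$, since this change is triangular with diagonal entries $\pm1$. The part of $h_jb^\lambda z^\mu$ of lowest degree in $b$ is $h_jp^\mu b^\lambda$. By (c), the right side is at most $\sum_\lambda\langle\calF'_{m-2|\lambda|}\rangle$. Summing with the help of \eqref{eq:two}, we obtain
\[
I_m\le\bigl(2^{N+1}2^{-N}-1\bigr)\kappa\,\frac{m^{2N+1}}{(2N+1)!}+O(m^{2N}).
\]
The lemma now follows from Step 2.
\end{proof}

\subsection{The jets of a valuation}
Let $w=e\cdot\ord_E$ be a homogeneous divisorial valuation over $V$, with $e$ a positive integer. For $m\gg0$, let $Z\subset V_\O/t^mV_\O$ be the closure of the image of its maximal divisorial set. It is an irreducible cone. Coordinates $x_1,\ldots,x_N$ are \emph{adapted} to $w$ if $w(\sum c_ix_i)=\min_{c_i\ne0}w(x_i)$ for all constants $c_i$.

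\begin{prop}\label{prop:gain}
For a suitable choice of $e$, the following hold for $m\gg0$.
\begin{enumerate}[(i)]
\item $[Z]=A(w)$, and in adapted coordinates the $\O$-span of $Z$ is $\bigoplus t^{w(x_i)}\O$ modulo $t^m$.
\item At a general point $z\in Z$, the space $T_z$ is an $\O$-module and $\II_z$ is $\O$-bilinear.
\item $A(w)-\sigma(w)\ge\frac12\nu(Z)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The local parametrization.} Choose a birational morphism $\pi\colon Y\to V$, with $Y$ smooth and affine, that is \'etale outside $E\subset Y$. Shrinking $Y$, choose \'etale coordinates $u_1,\ldots,u_N$ with $E=\{u_1=0\}$. Taylor's formula defines
\[
\Phi(a)=\pi\bigl(u_1(1+a_1),u_2+a_2,\ldots,u_N+a_N\bigr)=\pi+P\bigl(a+q(a)+O(|a|^3)\bigr).
\]
The coefficients of $\Phi$ are regular on $Y$. The matrix $P$ satisfies $\ord_E\det P=A(E)$, and $q$ is an $N$-tuple of quadratic forms over $\C(V)$. For any polynomial $G$, all coefficients of $G(\Phi)$ have order at least $\ord_EG$ along $E$.

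A general point $z\in Z$ comes from an arc $\omega$ on $Y$ with contact order $e$ along $E$, at a general point of $E$. Substituting $\omega$ into the coefficients gives a series $\Phi_\omega$ over $\O$, which parametrizes the nearby points of $Z$ as $a$ varies in $\O^N$. By generic smoothness, $T_z=P_\omega\O^N/t^mV_\O$. Up to a constant factor, $\II_z$ sends $P_\omega a$ to $P_\omega q_\omega(a)$ modulo $T_z$. This proves (ii) and the equality $[Z]=A(w)$. It also gives
\begin{equation}\label{eq:nu}
\nu(Z)=\bigl[\{a\in\O^N\mid q_\omega(a)\in\O^N\}\bigr].
\end{equation}
In adapted coordinates, the coefficients of $t^{w(x_i)}$ in $x_i(\omega)$ are linearly independent functions of $\omega$. Indeed, this holds for equal weights by adaptedness, and different weights are separated by rescaling $t$. Nakayama's lemma completes the proof of (i).

\emph{A generic perturbation.} Let $\mathbb{A}$ be the affine space of pairs $(q_0,s)$, where $q_0$ is an $N$-tuple of quadratic forms and $s\in\C^N$. Let $\K$ be an algebraic closure of $\C(Y\times\mathbb{A})$, and let $\val$ extend the order along $E\times\mathbb{A}$. Put $p=q+q_0$. By genericity, $p$ has no nontrivial zero and $p(a)=s$ has $2^N$ distinct solutions.

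These solutions are integral. Suppose instead that a solution $\alpha$ has a coordinate $\alpha_i$ of negative and minimal valuation, and put $y=\alpha/\alpha_i$. Then $q(y)+q_0(y)$ has positive valuation. The residue field of $\C(V)(y)$ has transcendence degree at most $N-1$ over $\C(E)$. Together with the other coefficients of $q_0$, it generates a field containing the $N$ coefficients of $a_i^2$ in $q_0$. This is impossible, because the residues of the coefficients of $q_0$ are algebraically independent over $\C(E)$.

\emph{The determinant.} Let $b_1,\ldots,b_N$ be new variables. Let $\calF$ be the family of monomials of degree at most $l$ in the $2N$ series $\Phi(a)$ and $b$. In each degree, we may replace the monomials in $\Phi$ by a basis of forms with maximal total order along $E$. By (a),
\[
\langle\calF\rangle\ge\bigl(\sigma(\ord_E)+o(1)\bigr)\frac{l^{2N+1}}{(2N+1)!}.
\]
Put $x'=P^{-1}(\Phi-\pi)$ and $z'=x'+b$. Passing to the monomials in $x'$ and $z'$ lowers $\langle\calF\rangle$ by $A(E)\binom{l+2N}{2N+1}$. Now use the variables $a$ and $b'=a+b-q_0(a)$, with weights $1$ and $2$. The lowest-weight parts of $x'$ and $z'$ are $a$ and $b'+p(a)$. By (b), (c) and Lemma \ref{lem:interp}, some solution $\alpha$ satisfies
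\begin{equation}\label{eq:wronsk}
\sigma(\ord_E)\le A(E)+\tfrac12\val J(\alpha).
\end{equation}

\emph{The base locus.} Normalize $Y\times\mathbb{A}$ in the field generated by $\alpha$. Let $E'$ be the divisor corresponding to $\val$, and let $e$ be its ramification index. This is our choice of $e$. Near a general point of $E'$, the functions $u_1^{1/e},u_2,\ldots,u_N,q_0,s$ are local analytic coordinates, and $\alpha$ is holomorphic.

A general arc $\omega$ with contact order $e$ lifts to this chart, with $q_0$ and $s$ general constants. Replacing $s$ by $s+s'$, we obtain $\alpha(s')\in\O[[s']]^N$ with
\[
q_\omega(\alpha(s'))=s+s'-q_0(\alpha(s')).
\]
The right side is integral. As $s'$ varies in $\O^N$, this defines a map from a smooth formal germ to the set in \eqref{eq:nu}, taken modulo a high power of $t$. Its derivative is the inverse of $dp_\alpha$, so the image of the derivative has codimension $-e\val J(\alpha)$. Hence $\nu(Z)\le-e\val J(\alpha)$. Together with \eqref{eq:wronsk}, this proves (iii).
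\end{proof}

\subsection{From the second fundamental form to a linear space}
We combine Lemma \ref{lem:birch} with the classical argument for the biduality theorem (cf.\ \cite[Chapter 1]{GKZ}).

\begin{lema}\label{lem:linear}
Let $Z$ be an irreducible cone in a vector space $\mathbb{E}$, and let $Z^\circ$ be a dense open subset of its smooth locus. There exist integers $\theta,k\ge0$, a subvariety $Y\subset Z^\circ$, a linear space $L\subset\mathbb{E}$ and a linear form $\xi$ such that
\[
\theta+k/2\le\nu(Z),\qquad\dim L=\dim Y+\theta,
\]
and the following hold for every $y\in Y$. The form $\xi$ vanishes on $T_y$, the kernel $T'_y$ of $\xi\circ\II_y$ has codimension $k$ in $T_y$, and
\[
y\in T'_y,\qquad T_yY\subset T'_y\subset L.
\]
\end{lema}

\begin{proof}
Apply Lemma \ref{lem:birch} at a general point $z$ to the forms $\xi\circ\II_z$ with $\xi\in T_z^\perp$. We obtain $\theta$ and $k$ with $\theta+k/2\le\nu(Z)$, and an irreducible variety
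\[
\Theta\subset\{(z,\xi)\mid z\in Z^\circ,\ \xi\in T_z^\perp,\ \rank(\xi\circ\II_z)=k\}
\]
of dimension $\dim\mathbb{E}-\theta$. After shrinking it, we may assume that $\Theta$ maps smoothly onto a smooth variety $\Theta^\vee\subset\mathbb{E}^\vee$. Fix $\xi\in\Theta^\vee$, let $Y$ be a component of the fibre over $\xi$, and put $L=(T_\xi\Theta^\vee)^\perp$. Then $\dim L=\dim Y+\theta$.

Let $(\dot y,\dot\xi)$ be tangent to $\Theta$ at $(y,\xi)$. Differentiating $\xi|_{T_y}=0$ gives
\[
\dot\xi(v)=-\xi(\II_y(\dot y,v))\qquad(v\in T_y).
\]
Every $\dot\xi\in T_\xi\Theta^\vee$ occurs in this way, so $T'_y\subset L$. Taking $\dot\xi=0$ gives $T_yY\subset T'_y$. Finally, $y\in T'_y$ because the tangent spaces of a cone are constant along its rays.
\end{proof}

\section{The proof of our main theorem}\label{sec:proof}

From now on, $\eps<1/3$.

\begin{thm}\label{thm:key}
Suppose that $(\calL,D)$ is semistable. For every homogeneous divisorial valuation $w$ over $V$ and all generators $f_1,\ldots,f_c$,
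\begin{equation}\label{eq:key}
A(w)-\gamma\sum w(f_i)-w(D)\ge\rho\,\sigma(w).
\end{equation}
Suppose that equality holds, and let $x_1,\ldots,x_N$ be adapted to $w$. Then the weights $w_i=w(x_i)$ give equality in \eqref{eq:HM} for suitable generators, and
\begin{equation}\label{eq:eq}
A(w)-\sum w(f_i)=(1-\eps)\sum w_i+w(D)/\gamma.
\end{equation}
\end{thm}

\begin{proof}
We may rescale $w$ so that Proposition \ref{prop:gain} applies. Take $m$ larger than all $w(f_i)$ and all values of $w$ on nonzero linear forms. Apply Lemma \ref{lem:linear} to $Z$, and put $A=A(w)$ and $k'=\dim T'_y-\dim Y\ge0$. Then
\[
[T'_y]=A+k,\qquad[Y]=A+k+k',\qquad[L]=A+k+k'-\theta.
\]
Each $T'_y$ is an $\O$-module, since $\II_y$ is $\O$-bilinear. Let $\Lambda\subset V_\O$ be the preimage of $\sum_{y\in Y}T'_y$. It is a lattice containing $Y$, and $[\Lambda]\ge[L]$. The linear condition $\ord\ell_j\ge w(\ell_j)$ holds on $Z$, hence on its tangent spaces. So $D(\Lambda)\ge w(D)$.

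Let $U=\bigoplus t^{w(f_i)}\O$. We have $f(z,z)\in U$ on $Z$, and by differentiation $f(z,v)\in U$ for $v\in T_z$. Thus the set $S$ of Proposition \ref{prop:count} contains all pairs $(y,v)$ with $y\in Y$ and $v\in T'_y$. It follows that
\[
A+k+k'/2\ \ge\ \tfrac12[S]\ \ge\ [U]+(1-\eps)(A+k+k'-\theta)+w(D)/\gamma.
\]
Since $\eps<(1-\eps)/2$, we deduce
\begin{align*}
[U]+w(D)/\gamma&\le\eps A+(1-\eps)\theta+\eps k-(\tfrac12-\eps)k'\\
&\le\eps A+(1-\eps)\nu(Z)\\
&\le\eps A+2(1-\eps)(A-\sigma(w)).
\end{align*}
Multiplying by $\gamma$ and using \eqref{eq:const} gives \eqref{eq:key}.

Equality forces $k=k'=0$. Then $Y$ is dense in $Z$, so $\Lambda=\bigoplus t^{w_i}\O$ by Proposition \ref{prop:gain}(i). Moreover, Proposition \ref{prop:count} is then an equality with $\frac12[S]=A$, which is \eqref{eq:eq}. Its last assertion, for this diagonal lattice, is equality in \eqref{eq:HM}.
\end{proof}

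To pass to $X$, we thicken the arcs of a valuation in the normal directions.

\begin{lema}\label{lem:thick}
Suppose that $\widehat X$ is a normal complete intersection. Let $v=\ord_E$ for a prime divisor $E$ over $X$. Let $\calF$ be the filtration of $R$ generated by finitely many nonzero homogeneous elements $g$ with weights $v(g)$. For $M\gg0$, there is a homogeneous divisorial valuation $w$ over $V$ that agrees with $v$ on linear forms and satisfies
\[
A(w)\le A_X(E)+cM,\qquad w(f_i)\ge M,\qquad\sigma(w)\ge\sigma(\calF)+cM/2.
\]
\end{lema}

\begin{proof}
Put $e=v(\mathrm{Jac})$ and $m=M-e$. Let $Z_0\subset V_\O/t^mV_\O$ be the closure of the image of the maximal divisorial set of $v$. By (A2), $[Z_0]=cm+A_X(E)+e$. Consider the cylinder
\[
\{x\in V_\O\mid x\bmod t^m\in Z_0,\ f(x,x)\equiv0\bmod t^M\}.
\]
A general point of $Z_0$ lifts to an arc $x$ on $\widehat X$ for which $f(x,V_\O)$ has colength $e$ in $W_\O$. In particular, $f(x,V_\O)\supset t^eW_\O$. The arc $x+t^my$ lies in the cylinder exactly when $f(x,y)\in t^eW_\O$, a condition of codimension $ce-e$ on $y$. So the cylinder has a component of codimension $A_X(E)+cM$ that dominates $Z_0$. This component is invariant under scaling.

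Let $w$ be its valuation, given by (A1). The first two inequalities hold, and $w(G)=v(G|_{\widehat X})$ whenever the latter is less than $m$. For large $M$, this applies to linear forms and to fixed lifts of the generators of $\calF$. Hence every homogeneous element of $R$ has a lift $G$ with $w(G)$ at least its weight in $\calF$. Lift in this way a homogeneous basis of $R$ of maximal total weight in each degree. The products $Gf^\lambda$ form a basis of the polynomial ring, and $w(Gf^\lambda)\ge w(G)+M|\lambda|$. This gives the third inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
\emph{(i) implies (iii).} By Theorem \ref{thm:key}, $\beta(E)\ge0$ for every divisor $E$ over $\P^{N-1}$. The pair is klt because $\sigma(\ord_E)>0$. Now use (K1).

\emph{(iii) implies (i).} Adding a constant to all weights does not affect \eqref{eq:HM}, so we may assume that the least weight is zero. If some weight is nonzero, we get a monomial valuation over $\P^{N-1}$ with $A=\sigma=\sum w_i$. The inequality $\beta\ge0$ for it is \eqref{eq:HM}.

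\emph{(i) implies (ii).} By Corollary \ref{cor:can} and its proof, Lemma \ref{lem:thick} applies. Substitute its valuation into \eqref{eq:key}. The terms in $M$ cancel because $1-\gamma=\rho/2$, and we obtain
\begin{equation}\label{eq:onX}
A_X(E)-\ord_E(D|_X)\ge\rho\,\sigma(\calF).
\end{equation}
If $\calF$ is generated by one element $g$ with $v(g)>0$, then $\sigma(\calF)=v(g)/\deg g>0$. So $(X,D|_X)$ is klt. If $E$ is dreamy, we can take $\calF$ to be the filtration of $v$, and \eqref{eq:onX} says that $\beta(E)\ge0$. We conclude by (K1).

\emph{(ii) implies (iii).} Apply (K4) with $L=\O(2)$, where $r/d=\rho/2=1-\gamma$. The ratio $r/d$ is the same for the resulting cone, so we may repeat the construction $c$ times. Thus $\Proj R[y_1,\ldots,y_c]$, with $\deg y_i=2$, is K-semistable for the boundary $\gamma\sum\{y_i=0\}+D$. It is the fibre at $t=0$ of the family
\[
\{f_i=ty_i,\ 1\le i\le c\}\subset\P(1^N,2^c)\times\mathbb{A}^1.
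\]
The other fibres are $(\P^{N-1},\gamma\sum Q_i+D)$, so (K3) applies.

\emph{Degenerations with Futaki invariant zero.} Suppose that $(\calL,D)$ is semistable and that $E$ is a dreamy divisor over $X$ with $\beta(E)=0$. We claim that $v=\ord_E$ comes from a one-parameter subgroup with semistable limit.

All inequalities leading to \eqref{eq:onX} are now equalities. By Theorem \ref{thm:key}, the weights $w_i=v(x_i)$ in adapted coordinates give equality in \eqref{eq:HM}, and
\[
A_X(E)=(1-\eps)\sum w_i+v(D)/\gamma.
\]
The limit tuple is semistable. By Corollary \ref{cor:can}, the initial forms of suitable generators then define an integral complete intersection. So the weights $w_i$ induce a valuation $v'\le v$ on $R$. Let $u_i$ be the weights of these initial forms. Using equality in \eqref{eq:HM}, and then \eqref{eq:const}, we get
\[
\rho\,\sigma(v')=\rho\Bigl(\sum w_i-\tfrac12\sum u_i\Bigr)=(1-\eps)\Bigl(\sum w_i+v(D)\Bigr)=A_X(E)-v(D)=\rho\,\sigma(v).
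\]
Let $g\in R$ be nonzero and homogeneous of positive degree. Its initial form is a nonzerodivisor in the graded ring of $v'$, so $R$ has a basis of the form $\{g^jh\}$ that computes $\sigma(v')$. Evaluating $v$ on this basis gives
\[
\sigma(v)\ge\sigma(v')+\frac{v(g)-v'(g)}{\deg g}.
\]
Hence $v=v'$. This proves the claim, and the central fibre of the degeneration defined by $E$ is the pair of the limit tuple.

\emph{Polystability and stability.} Suppose that $(\calL,D)$ is polystable. By (K1), (K2) and the claim, the K-polystable degeneration of $(X,D|_X)$ is the pair of a semistable limit of $(\calL,D)$. This limit lies in the orbit of $(\calL,D)$, so $(X,D|_X)$ is K-polystable.

Conversely, suppose that $(X,D|_X)$ is K-polystable. The tuple is semistable, so a one-parameter subgroup degenerates it to a polystable tuple. The resulting special test configuration has a K-semistable central fibre, and hence Futaki invariant zero. It is therefore a product, and the components of the boundary are constant in it. By the Grothendieck--Lefschetz theorem, $\operatorname{Pic}X$ is generated by $\O(1)$, so isomorphisms between the fibres are linear. Thus the limit tuple lies in the orbit of $(\calL,D)$, which is therefore polystable.

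For the same reason, the stabilizer of the tuple in $\PGL(N)$ has finite index in $\operatorname{Aut}(X,D|_X)$. The assertion on stability follows from (K2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The equivalence is Theorem \ref{thm:log} with $D=0$. It gives a morphism from $\mathcal{G}=[\Gr(c,S^2V^\vee)^{\mathrm{ss}}/\PGL(N)]$ to the K-moduli stack. The stack $\mathcal{G}$ is irreducible, and it is nonempty because it contains the smooth complete intersections.

For $X$ in $\mathcal{G}$, we have $H^i(X,\O(j))=0$ for $i=1,2$ and all $j$. In any deformation of $X$, the bundle $\O(1)$ therefore extends uniquely, \'etale locally on the base. Its sections and the $c$ quadratic relations among them extend as well. Since isomorphisms are linear and GIT semistability is open, the morphism is an open immersion.

Its image is also closed. Let $X'$ be a K-semistable limit of a family in $\mathcal{G}$ over a punctured curve. The GIT quotient is projective, so after a finite base change the family also has a GIT polystable limit $X''$. This limit is K-polystable. By (K2), $X'$ degenerates to $X''$, and so $X'$ lies in the open substack $\mathcal{G}$. Thus $\mathcal{G}$ is a connected component. Passing to good moduli spaces completes the proof.
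\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:disc}]
Take weights with $\sum w_j=0$ and generators with symmetric matrices $M_i$, and put $u_i=w(f_i)$. The $(j,k)$ entry of $M_i$ vanishes unless $w_j+w_k\ge u_i$. So every monomial $\lambda^\mu$ that occurs in $\det(\sum\lambda_iM_i)$ satisfies $\sum\mu_iu_i\le0$. If $\Delta(\calL)$ is semistable, the convex hull of these exponents contains $(N/c,\ldots,N/c)$. Then $\sum u_i\le0$, which is \eqref{eq:HM}.

Suppose that $\Delta(\calL)$ is stable and that $\sum u_i=0$. The point $(N/c,\ldots,N/c)$ is now interior, so all $u_i$ vanish. Only entries with $w_j+w_k=0$ contribute to the determinant. If some weight $a$ is positive, the determinant is divisible by the square of the determinant of the block that pairs the weights $a$ and $-a$. This cannot happen when $\Delta(\calL)$ is reduced, so in that case $\calL$ is stable. Theorem \ref{thm:main} gives the first two assertions.

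Finally, a plane curve of degree $N\ge19$ with only ADE singularities has log canonical threshold greater than $1/2>3/N$. It is therefore stable by \cite[Corollary 2.8.1]{HZ}.
\end{proof}

\section{Further questions}\label{sec:q}

Corollary \ref{cor:can} needs only $N>4c$. The stronger bound enters once, when $\eps k$ is compared with $(1-\eps)k/2$ in the proof of Theorem \ref{thm:key}.

\begin{que}
Does Theorem \ref{thm:main} hold for all $N>4c$? By Example \ref{exe:four}, this constant would be optimal.
\end{que}

Proposition \ref{prop:gain} uses only the second-order geometry of $Z$. For the order of vanishing along a reduced irreducible hypersurface of degree $d\ge2$, it gives $A-\sigma\ge1/2$, while the true value is $1-1/d$. It is thus sharp for quadrics but not in higher degree.

\begin{que}
Is there a version of Proposition \ref{prop:gain} for higher-order contact that proves the K-stability of smooth Fano complete intersections of arbitrary multidegree?
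\end{que}

\end{document}
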